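\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amscd,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\f}{{\mathcal F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Ztr}{\Z_{tr}}
\newcommand{\Nis}{{\rm Nis}}
\newcommand{\Zar}{{\rm Zar}}
\newcommand{\Sm}{{\rm Sm}}
\newcommand{\cosk}{\operatorname{cosk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\begin{document}

\title{Integral descent for motivic homology theories\\ over arbitrary fields}
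\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that motivic homology (for example Suslin homology) and motivic
Borel-Moore homology satisfy descent for hyperenvelopes over every field
and with all coefficients. We do not use resolution of singularities, and
we do not invert the characteristic. We also extend Geisser's general
descent theorems to unbounded complexes.
\end{abstract}

\section{Introduction}
Let $X$ be a noetherian scheme, and $\f$ a covariant functor from proper
$X$-schemes to complexes of abelian groups, possibly unbounded. By an
abstract blow-up square we mean a cartesian square
\begin{equation}\label{square}
\begin{CD}
Z'@>>> Y'\\
@VVV @VVV\\
Z@>>> Y
\end{CD}
\end{equation}
in which $Z$ is closed in $Y$, and $Y'\to Y$ is proper and an isomorphism
over $Y-Z$. We say that $\f$ has the {\it blow-up property} if the total
complex of
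$$\f(Z')\to \f(Y')\oplus\f(Z)\to \f(Y)$$
is acyclic for all such squares.

Let $N$ be one of the following sets: $\{1\}$, the positive integers prime
to a given prime $l$, or all positive integers. A proper map is an
{\it $N$-envelope} if each of its fibers has a closed point with degree in
$N$. An augmented simplicial scheme $X_\bullet\to X$ is an
{\it $N$-hyperenvelope} if $X_0\to X$ and all maps
$X_{n+1}\to(\cosk_nX_\bullet)_{n+1}$ are $N$-envelopes. The first two
choices of $N$ give the hyperenvelopes and the $l$-hyperenvelopes of
\cite{geisser}. The total complex $\f(X_\bullet)$ is formed with direct
sums.

\begin{theorem}\label{general}
Let $\f$ have the blow-up property. Suppose that for finite flat maps
$p:Y'\to Y$ with degree in $N$ there are maps of complexes
$p^*:\f(Y)\to\f(Y')$ which commute with push-forward in cartesian squares,
and for which $p_*p^*$ is a quasi-isomorphism (this is automatic if
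$N=\{1\}$). Then
$$\f(X_\bullet)\to\f(X)$$
is a quasi-isomorphism for every $N$-hyperenvelope $X_\bullet\to X$.
\end{theorem}

Geisser \cite[Thms.~1.1, 1.2]{geisser}, building on Gillet \cite{gillet},
proved this for complexes in non-negative degrees, with $p_*p^*$ equal to
the degree. For related unbounded results see \cite{ehik} (the
cdh-topology) and \cite[Thm.~5.2.3]{hp} (Borel-Moore homology of
orientable motivic spectra).

The difficulty in applying such a theorem to motivic homology is to verify
the blow-up property. For this reason the descent theorem
\cite[Thm.~1.3]{geisser} requires a perfect field, and in addition either
resolution of singularities, or $\Z_{(l)}$-coefficients with $l$ different
from the characteristic. Our main result removes all of these hypotheses.
Given an abelian group $A$, call a proper map an {\it $A$-envelope} if each
fiber carries a zero-cycle whose degree acts invertibly on $A$, and define
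$A$-hyperenvelopes accordingly. A hyperenvelope is an $A$-hyperenvelope for
every $A$, and an $l$-hyperenvelope is one for every $\Z_{(l)}$-module $A$.

\begin{theorem}\label{main}
Let $X$ be separated and of finite type over an arbitrary field $k$, let
$A$ be any abelian group, and let $X_\bullet\to X$ be an
$A$-hyperenvelope. For all $r\in\Z$ there are spectral sequences
\begin{align*}
E^1_{p,q}=H_q(X_p,A(r))&\Rightarrow H_{p+q}(X,A(r)),\\
E^1_{p,q}=H_q^{BM}(X_p,A(r))&\Rightarrow H^{BM}_{p+q}(X,A(r)).
\end{align*}
\end{theorem}

The condition on the fibers cannot be weakened, see Proposition
\ref{sharp}. The theorem rests on the following acyclicity theorem. We
write $\Ztr(Y)=c_{equi}(Y,0)$ for the sheaf on $\Sm/k$ of finite
correspondences to a possibly singular scheme $Y$, and
$C_*(P)=P(-\times\Delta^*)$.

\begin{theorem}\label{acyclic}
Let $k$ be any field and $P$ a presheaf with transfers on $\Sm/k$. Suppose
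that for every connected smooth $U$ and every $a\in P(U)$ there is a proper
birational map $Y\to U$, with $Y$ integral, such that
$$\Ztr(Y)\longrightarrow\Ztr(U)\stackrel{a}{\longrightarrow}P_\Nis$$
is zero. Then $C_*(P)_\Zar$ is acyclic. This applies in particular if $P$
is a presheaf with transfers on all separated $k$-schemes of finite type
with $P_{cdh}=0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be separated and of finite type over a field, and $A$ an abelian
group.
\begin{enumerate}
\item Abstract blow-up squares induce long exact sequences of the groups
$H_i(-,A(r))$ and of the groups $H_i^{BM}(-,A(r))$.
\item For $Z\subseteq X$ closed there is a long exact sequence
$$\cdots\to H_i^{BM}(Z,A(r))\to H_i^{BM}(X,A(r))\to
H_i^{BM}(X-Z,A(r))\to\cdots.$$
\item We have $H_i^{BM}(X,A(r))\cong CH_r(X,i-2r,A)$. In particular, Suslin
homology of a proper $X$ is given by $H_i^S(X,A)\cong CH_0(X,i,A)$.
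\end{enumerate}
\end{corollary}

Over perfect fields, acyclicity for $P_{cdh}=0$ is due to Friedlander and
Voevodsky \cite[Thm.~5.5(2)]{fv} under resolution of singularities, and to
Kelly \cite[Thm.~5.3.1]{kelly} after inverting the characteristic.
Integrally and unconditionally, Geisser and Schmidt \cite[Prop.~5.2]{gs}
obtained the blow-up sequence of Suslin homology in degrees at most one,
and Suslin \cite[Thm.~2.1]{suslin} proved the comparison with higher Chow
groups for affine schemes. Resolution of singularities over perfect fields
has recently been announced, see for example \cite{tian}; granting it, the
arguments of \cite{fv} and \cite{geisser} apply over such fields. Our proof
is independent of these announcements. Over an imperfect field one cannot
reduce to smooth schemes in this way, as a non-trivial purely inseparable
extension of $k$ admits no cover by a smooth $k$-scheme.

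Theorem \ref{acyclic} reduces to one statement: the fundamental class of
the simplex $\Delta^q$ modulo its boundary lifts to the Suslin homology of
every modification $Y$ of $\Delta^q$. We prove this without improving the
singularities of $Y$. The torus translates of $Y$ form an equidimensional
family over a toric variety. For such a family we construct a Gysin map
with values in cycles on the singular total space, and Voevodsky's
cancellation theorem removes the resulting twist. The toric step plays the
role of the blow-ups of faces in Bloch's moving lemma \cite{bloch}.

\section{Presheaves with transfers}
Except in \S 3, schemes are separated and of finite type over a field $k$.
Presheaves are evaluated on localizations and henselizations by taking
colimits. A function field is the function field of a connected smooth
$k$-scheme, and cohomology is Nisnevich cohomology.

Let $F$ be a homotopy invariant presheaf with transfers. The following
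results of Voevodsky \cite{vpre} hold over every field.
\begin{enumerate}
\item[(V1)] $F_\Nis$ is homotopy invariant, and the $H^i(-,F_\Nis)$ are
presheaves with transfers \cite[13.1, 13.4, 22.3]{mvw}.
\item[(V2)] If $F$ vanishes on function fields, then $F_\Zar=0$
\cite[Lecture 11]{mvw}.
\item[(V3)] If $K$ is a function field and $U\subseteq\A^1_K$ is open, then
$F(U)=F_\Nis(U)$, and $H^i(U,F_\Nis)=0$ for $i>0$ \cite[Lecture 22]{mvw}.
\end{enumerate}

\subsection{Strict homotopy invariance}

\begin{theorem}\label{strict}
Over any field, the presheaves $H^n(-,F_\Nis)$ are homotopy invariant.
\end{theorem}

For perfect fields this is Voevodsky's theorem \cite[13.8]{mvw}. Suslin
\cite{suslinnp} treated imperfect fields away from the characteristic, and
the general statement is due to Druzhinin \cite{druzhinin}. Since the
latter is a preprint, we include a short proof. Its first step, on supports
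which are finite over a henselian base, also occurs in \cite{druzhinin};
for the second step we use Gabber's presentation lemma instead. The
following lemma is a variant of \'etale excision \cite[Lecture 21]{mvw}.

\begin{lemma}\label{excision}
Let $S$ be the henselization of a smooth scheme at a point, and let
$Z\subseteq L=\A^1_S$ be closed and finite over $S$. Let $\pi:Y\to L$ be
\'etale, with $Y$ affine and $\pi^{-1}(Z)\cong Z$. After shrinking $Y$
around $Z$, the map
$$G(L-Z)\oplus G(Y)\to G(Y-Z)$$
is surjective for every homotopy invariant presheaf with transfers $G$.
\end{lemma}

\begin{proof}
a) We first arrange that $Y$ is open in a projective $S$-scheme $\bar Y$
with $Y_\infty=\bar Y-Y$ finite over $S$. Discard the components of $Y$
which miss $Z$, and let $Y_1$ be the normalization of $\PP^1_S$ in $Y$.
Choose a function on $Y$ which is neither zero nor a unit on any component
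of the closed fiber $Y_s$. As $S$ is henselian, its zero scheme has an open
and closed part $D$ which is finite over $S$ and contains all zeros on
$Y_s$. Then $D$ is a Cartier divisor on $Y_1$.

Because $D$ is affine, the transition maps between the noetherian modules
$H^1(Y_1,\OO(\nu D))$ are surjective, hence bijective for large $\nu$. So a
generator of $\OO(\nu D)$ on the semi-local scheme $D$ lifts to a global
section. Together with the canonical section it defines
$h:Y_1\to\PP^1_S$ with $h^{-1}(\infty)=D$ as sets. The map $h$ is
non-constant on every component of $Y_s$, and constant on those components
of the closed fiber of $Y_1$ which miss $Y$. Let $Y_1\to\bar Y\to\PP^1_S$
be its Stein factorization. By Zariski's main theorem a neighborhood of
$Y_s$ in $Y$ is open in $\bar Y$, and $\bar Y_s-Y_s$ is finite. Replace $Y$
by an affine open subset of this neighborhood which contains the closed
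points of $Z$ and the generic points of $Y_s$. Then $Y_\infty$ is proper
over $S$ with finite closed fiber, hence finite.

b) Products are now over $S$. Let $\OO(1)$ be ample on $\bar Y$, and
trivialize it on $Z\amalg Y_\infty$. Let $\delta$ be the canonical section
of $\OO(\Gamma)$, for $\Gamma\subseteq Y\times\bar Y$ the diagonal. On
$Y\times Y$ we have $\pi(y')-\pi(y)=\delta u$ for a section $u$ of
$\OO(-\Gamma)$. This section has no zeros on $Y\times Z$, since $\pi$ is
\'etale and $\pi^{-1}(Z)=Z$. For large $\nu$, Serre vanishing provides
sections $s$ of $\OO(\nu)$ on $L\times\bar Y$ and $s'$ of
$\OO(\nu)(-\Gamma)$ on $Y\times\bar Y$ with
$$s|_{L\times Z}=t-\pi(y),\quad s|_{L\times Y_\infty}=1,\quad
s'|_{Y\times Z}=u,\quad s'|_{Y\times Y_\infty}=\delta^{-1},$$
where $t$ is the coordinate of $L$. Their zero schemes are proper and
affine over the first factor, and define finite correspondences
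$\varphi:L-Z\to Y-Z$ and $\psi:Y\to Y-Z$. The sections $\pi^*s$ and
$\delta s'$ agree on $Y\times(Z\amalg Y_\infty)$. Thus the zero scheme of
$(1-\lambda)\pi^*s+\lambda\delta s'$ is a homotopy
$(Y-Z)\times\A^1_S\to Y-Z$ from $\varphi\pi$ to $\id+\psi|_{Y-Z}$. Hence
$g=\pi^*\varphi^*g-(\psi^*g)|_{Y-Z}$ for all $g\in G(Y-Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strict}]
Finite fields are perfect, so let $k$ be infinite. We omit the coefficients
and use induction on $n$, starting from (V1). Let $n>0$. By induction, the
Leray spectral sequence for $p:\A^1_S\to S$ gives an exact sequence
\begin{equation}\label{leray}
0\to H^n(S)\to H^n(\A^1_S)\to H^0(S,R^np_*F_\Nis)
\end{equation}
for smooth $S$. We have to show that the last map is zero.

a) If $\alpha\in H^n_Z(\A^1_S)$ with $Z$ finite over $S$, then the image of
$\alpha$ in $H^n(\A^1_S)$ comes from $H^n(S)$. Indeed, by \eqref{leray} it
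is enough to show that the image vanishes if $S$ is henselian local. Then
$Z$ is a finite sum of henselian local schemes, and the henselizations of
$\A^1_S$ at their closed points are acyclic. So $\alpha$ dies in $H^n(Y)$
for some $Y$ as in Lemma \ref{excision}, that is, $\alpha|_Y$ is the
boundary of a class in $H^{n-1}(Y-Z)$. The lemma for $G=H^{n-1}$ and the
isomorphism $H^n_Z(\A^1_S)\cong H^n_Z(Y)$ show that $\alpha$ is the
boundary of a class in $H^{n-1}(\A^1_S-Z)$.

b) Let $\alpha\in H^n(S\times\A^1)$ be arbitrary, with $S$ connected. We
use induction on $\dim S$. Every class on $\A^1_{k(S)}$ has finite support,
hence vanishes by a). Thus $\alpha$ has support in $Z\times\A^1$ for a
proper closed subset $Z$ of $S$. By Gabber's lemma \cite[Thm.~3.1.1]{chk},
after shrinking $S$ around any given point of $Z$ there is an \'etale map
$\phi:S\to\A^1_V$, with $V$ smooth, such that $Z$ is finite over $V$,
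$\phi|_Z$ is a closed embedding, and $\phi^{-1}\phi(Z)=Z$. By excision,
$\alpha$ is the pull-back of a class on $\A^1_{V\times\A^1}$ whose support
$Z\times\A^1$ is finite over $V\times\A^1$. By a), $\alpha$ comes from
$H^n(V\times\A^1)$. Since $\dim V<\dim S$, we are done.
\end{proof}

\subsection{Cancellation}
Let $\D$ be the tensor triangulated category obtained from the bounded
above derived category of Nisnevich sheaves with transfers by inverting
$\A^1$-weak equivalences. We write $M(Y)$ for $\Ztr(Y)$ viewed in $\D$, and
$M(Y,Y')$ for the quotient by $\Ztr(Y')$. For a presheaf with transfers $P$
and a smooth $X$,
\begin{equation}\label{rep}
\Hom_\D(M(X)[i],P_\Nis)\cong H^{-i}(X,C_*(P)_\Nis).
\end{equation}
This is \cite[13.12, 14.16]{mvw}, where perfectness of $k$ is used only
through Theorem \ref{strict}. Also for singular $Y$, we have
$M(Y\times\A^1)\cong M(Y)$, and the \v Cech complex of a Zariski or
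Nisnevich cover of $Y$ resolves the sheaf $\Ztr(Y)$ \cite[6.12, 6.14]{mvw}.
In particular, affine bundles induce isomorphisms in $\D$.

Fix $m\geq0$. For $Y'\subseteq Y$ closed, define Nisnevich sheaves
$$\Theta(Y)=\Ztr(Y\times\A^m)/\Ztr(Y\times(\A^m-0)),\qquad
\Theta(Y,Y')=\Theta(Y)/\Theta(Y'),$$
and put $\Theta=\Theta(\Spec k)\cong\Z(m)[2m]$. The product of cycles gives
a natural map $\mu:M(Y,Y')\otimes\Theta\to\Theta(Y,Y')$. We do not claim
that $\mu$ is an isomorphism for singular $Y$.

\begin{proposition}\label{cancel}
For smooth $X$ and any closed pair $(Y,Y')$, the map
$\sigma(y)=\mu\circ(y\otimes\id)$ is an isomorphism
$$\Hom_\D(M(X)[q],M(Y,Y'))\to\Hom_\D(M(X)[q]\otimes\Theta,\Theta(Y,Y')).$$
\end{proposition}

\begin{proof}
We can assume $Y'=\emptyset$. Put $\G=\A^1-0$, and let
$Y\wedge\G^{\wedge m}$ be the summand of $\Ztr(Y\times\G^m)$ which is
reduced in each factor $\G$. The standard cover of $\A^m-0$ and homotopy
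invariance identify $\Theta(Y)$ with $(Y\wedge\G^{\wedge m})[m]$,
compatibly with products of cycles. Voevodsky \cite[Cor.~4.9]{vcancel}
shows that the product with the identity,
$$C_*(\Ztr(Y))(U)\to C_*(Y\wedge\G)(U\wedge\G),$$
is a quasi-isomorphism for {\it all} separated schemes $U,Y$ of finite type
over a noetherian base. We apply this $m$ times. By \eqref{rep} it remains
to see that
$$Rp_*C_*(P)_\Nis\cong C_*(P(-\times\G))_\Nis$$
for $p:X\times\G\to X$ and every presheaf with transfers $P$. Passing to
homology presheaves, we need $Rp_*F_\Nis\cong F(-\times\G)_\Nis$ for
homotopy invariant $F$. The presheaves $H^i(-\times\G,F_\Nis)$ are homotopy
invariant by Theorem \ref{strict}, so by (V2) this can be checked on
function fields, where it is (V3).
\end{proof}

For smooth $X$ we have $\Hom_\D(M(X),\Theta)\cong CH^m(X)$, naturally in
$X$. If $V\subseteq X$ is closed of pure codimension $m$, then the group
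with supports $\Hom_\D(M(X,X-V),\Theta)$ is free on the components of $V$,
compatibly with smooth pull-back. This follows from the comparison with
higher Chow groups, valid over any field \cite{vchow}, and localization
\cite{bloch}.

\begin{lemma}\label{tau}
There is a map $\tau:\Theta\to M(\PP^m)$ such that
$c\circ\tau=\pm\deg(c)\cdot\id$ for all $c\in CH^m(\PP^m)$.
\end{lemma}

\begin{proof}
Up to sign, the class of a rational point $0$ is the projection
$M(\PP^m)\to M(\PP^m,\PP^m-0)\cong\Theta$, and we need a section. The fiber
is $M(\PP^{m-1})$, by induction an iterated extension of the $\Z(i)[2i]$
with $i<m$. By Proposition \ref{cancel}, $\Hom_\D(\Z(m),\Z(i)[*])$ is a
summand of the reduced cohomology of $\G^{m-i}$ with coefficients in $\Z$,
which is zero. So there is no obstruction.
\end{proof}

\section{Proof of the general descent theorem}
All schemes in this section are proper over $X$. Note that $N$-envelopes
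are stable under composition and base change.

\subsection{Functors to abelian groups}
The first step is essentially the argument of \cite[\S3]{geisser}.

\begin{proposition}\label{heart}
Theorem \ref{general} holds for a functor $H$ with values in abelian
groups, placed in degree zero.
\end{proposition}

\begin{proof}
Let $Y\to S$ be an $N$-envelope. For $T\to S$, let $K(T)$ be the augmented
complex obtained by applying $H$ to the \v Cech nerve of $Y\times_ST\to T$.
Then $K$ turns abstract blow-up squares into short exact sequences. We show
by noetherian induction on $S$ that every $K(T)$ is exact. We can assume
that $S$ is reduced and non-empty.

Take a point of $Y$ with degree in $N$ over a generic point of $S$.
Flattening its closure \cite{rg}, we find maps $S_2\to S_1\to S$ such that
$S_1\to S$ is an isomorphism outside a proper closed subset, $S_2\to S_1$
is finite flat with degree in $N$, and $S_2\to S$ lifts to $Y$. If $T$ maps
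to $S_2$, then the lift contracts $K(T)$. If $T$ maps to $S_1$, then $p^*$
and $p_*$ exhibit $K(T)$ as a summand of $K(T\times_{S_1}S_2)$. The general
case follows from the blow-up property and the induction hypothesis.

Consider the topology whose coverings are single $N$-envelopes. We have
shown that all augmented \v Cech complexes of the presheaf
$H^\vee=\Hom(H,\Q/\Z)$ are exact. By Cartan's criterion, $H^\vee$ is a
sheaf without higher cohomology on any object. The spectral sequence of the
hypercovering $X_\bullet$ \cite[V, \S7]{sga4} now shows that
$H^\vee(X)\to H^\vee(X_\bullet)$ is a quasi-isomorphism, and hence so is
$H(X_\bullet)\to H(X)$.
\end{proof}

\subsection{The general case}
Truncating $\f$ would destroy the blow-up property, so we filter by
dimension instead. The cone of $\f(X_\bullet\times_XT)\to\f(T)$ has the
blow-up property as a functor of $T$, and is acyclic for $T=\emptyset$. By
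noetherian induction we can assume that it is acyclic for all closed
subschemes $T\neq X$, and then that $X$ is integral. Let $\eta$ be the
generic point. For $d\geq-1$ put
$$\f_d(Y)=\colim_W\f(W),$$
where $W$ runs through the closed subschemes of $Y$ with
$\dim W_\eta\leq d$. Then $\f=\colim_d\f_d$.

a) Each $\f_d$ satisfies the hypotheses of the theorem. This is clear for
the maps $p^*$. Given a square \eqref{square}, consider the pairs of closed
subschemes $W\subseteq Y$ and $W'\subseteq W\times_YY'$, with generic
fibers of dimension at most $d$, for which $W'\to W$ is an isomorphism over
$W-Z$. The schemes $W'\cap Z'$, $W'$, $W\cap Z$, $W$ form abstract blow-up
squares, and they are cofinal in the four colimits. Hence $\f_d$ has the
blow-up property. Consequently the cone $\gr_d$ of $\f_{d-1}\to\f_d$ also
satisfies the hypotheses.

b) The theorem holds for $\f_{-1}$ by the induction hypothesis, because
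$\f_{-1}(Y)=\colim_{T\neq X}\f(Y\times_XT)$.

c) Let $d\geq0$ and $H=H_j(\gr_d)$. We claim that $H(Z)\to H(Y)$ is
injective for $Z\subseteq Y$ closed. Passing to the colimit, we can assume
$\dim Y_\eta\leq d$. Let $Y'$ be the schematic closure of $Y-Z$. Then
$\dim(Y'\cap Z)_\eta<d$, so that $\gr_d(Y'\cap Z)$ is acyclic and
$H(Y)=H(Z)\oplus H(Y')$. This proves the claim.

By c), the long exact blow-up sequences of $\gr_d$ break up into short
exact sequences. So Proposition \ref{heart} applies to all $H_j(\gr_d)$.
The filtration of $\gr_d(X_\bullet)$ by simplicial degree is bounded below
and exhaustive, hence its spectral sequence converges, and the theorem
holds for $\gr_d$. Using b), it follows for all $\f_d$, and in the colimit
for $\f$.\qed

\section{Proof of the acyclicity theorem}
Let $\Delta=\Delta^q\subseteq\A^{q+1}$ be the hyperplane $\sum t_i=1$, and
$\partial\Delta$ the union of its faces $t_i=0$. For a closed pair $(Y,Y')$
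we have, by \eqref{rep},
$$H_q^S(Y,Y'):=H_q\big(C_*(\Ztr(Y))(k)/C_*(\Ztr(Y'))(k)\big)
=\Hom_\D(\Z[q],M(Y,Y')).$$
The identity map defines a class $\iota\in H_q^S(\Delta,\partial\Delta)$.

\begin{theorem}\label{lift}
Let $k$ be any field, $\pi:Y\to\Delta$ a proper birational map with $Y$
integral, and $\partial Y=\pi^{-1}(\partial\Delta)$. Then $\iota$ lies in
the image of
$$\pi_*:H_q^S(Y,\partial Y)\to H_q^S(\Delta,\partial\Delta).$$
\end{theorem}

By Chow's lemma we can assume that $Y$ is closed in $\Delta\times\PP^m$,
with $m\geq1$. The sheaves $\Theta(-)$ are formed with this $m$.

\subsection{A toric family}
Let $T=\G^{q+1}$ be the torus of the toric variety $B_0=\A^{q+1}-0$. A
regular subdivision of the fan of $B_0$ gives a smooth toric variety $B$
and a proper birational map $x=(x_0,\ldots,x_q):B\to B_0$. We put
$\partial B=B-T$. This is a strict normal crossing divisor, and on each of
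its components some $x_i$ vanishes. For a scheme $S$ over $B$, let
$\partial S$ be the preimage of $\partial B$. Define subschemes of
$B\times\A^{q+1}$ by
$$E=\Big\{\sum x_iu_i=1\Big\}\ \subseteq\
\Omega_0=\Big\{\sum x_iu_i\neq0\Big\},$$
and let $\rho:\Omega_0\to\Delta$ be the map $t_i=x_iu_i/\sum_jx_ju_j$. It
sends the preimage of each component of $\partial B$ into a face.

\begin{lemma}\label{xi}
There is a class $\xi\in H_q^S(E,\partial E)$ with $\rho_*\xi=\iota$.
\end{lemma}

\begin{proof}
We first show that $M(B,\partial B)\cong M(B_0,\partial B_0)$. The chart
$U_\kappa$ of a non-zero regular cone $\kappa$ is $\A^a\times\G^b$ with
$a>0$. Scaling the first coordinate to zero shows that
$M(U_\kappa,\partial U_\kappa)=0$.

Let $\kappa$ be a non-zero cone of $B_0$, and cover $U=x^{-1}(U_\kappa)$ by
the charts of the maximal cones $\kappa_1,\ldots,\kappa_s$ subdividing
$\kappa$. The sets $I$ with $\bigcap_{i\in I}\kappa_i\neq0$ form a
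subcomplex $\Sigma'$ of the simplex $\Sigma$ with vertices $1,\ldots,s$. In
the \v Cech complex computing $M(U,\partial U)$, the terms indexed by
$\Sigma'$ vanish in $\D$, and all others equal $M(T)$. So $M(U,\partial U)$
is the tensor product of $M(T)$ with the chain complex of the pair
$(\Sigma,\Sigma')$. But $\Sigma'$ is the nerve of a cover of a
cross-section of $\kappa$ by convex polytopes, hence contractible, and
$M(U,\partial U)=0$. Thus $x$ induces an isomorphism of relative motives
over every toric chart of $B_0$, including $T$, and therefore over $B_0$.

The map $E\to B$ is an affine bundle, pulled back from the analogous bundle
$E_0\to B_0$. Hence $M(E,\partial E)\cong M(E_0,\partial E_0)$. Finally,
the map of pairs $\rho:(E_0,\partial E_0)\to(\Delta,\partial\Delta)$ has
the section $x=t$, $u=(1,\ldots,1)$.
\end{proof}

Consider the cone
$$\hat Y=\Big\{(t,z)\in\A^{q+1}\times\PP^m:\ \sum t_i\neq0,\
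\big(t/\textstyle\sum t_i,z\big)\in Y\Big\}\cong\G\times Y.$$
The torus $T$ acts on $\A^{q+1}\times\PP^m$ through the first factor. The
part of $\Omega_0\times_\Delta Y$ lying over $T$ is the family of
translates $x^{-1}\hat Y$, and is isomorphic to $T\times\hat Y$. Let $V_0$
be its closure in $\Omega_0\times\PP^m$. Then $V_0$ is integral, the map
$V_0\to\Omega_0$ is proper and birational, and the projection to $Y$ is a
map of pairs $(V_0,\partial V_0)\to(Y,\partial Y)$.

The next argument is familiar from tropical compactifications
\cite{tevelev}.

\begin{lemma}\label{flat}
For a suitable choice of $B$, all fibers of $V_0\to B$ have dimension at
most $q+1$.
\end{lemma}

\begin{proof}
Let $\bar Y$ be the closure of $\hat Y$ in $\PP^{q+1}\times\PP^m$. The
translates $x^{-1}\bar Y$ define a map from $T$ to a projective Hilbert
scheme. In a $T$-equivariant Pl\"ucker embedding it has the form
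$x\mapsto[\sum_j\chi_j(x)v_j]$, with characters $\chi_j$ and linearly
independent vectors $v_j$. Choose a regular subdivision
\cite[\S2.6]{fulton} such that on each cone one of the linear forms
$\chi_j$ is minimal. On the corresponding chart all $\chi_i/\chi_j$ are
regular, so the map extends to $B$. The pull-back of the universal family
contains $V_0$, and its fibers have dimension $q+1$.
\end{proof}

\subsection{A Gysin map}
We need Nagata's proof of Noether normalization in families.

\begin{lemma}\label{nagata}
Let $(w_1,\ldots,w_n):V\to\A^n_B$ be quasi-finite, and suppose that the
fibers of $V\to B$ have dimension less than $n$. Then for all large $\nu$,
the functions $w_i-w_n^{\nu^i}$, $1\leq i<n$, define a quasi-finite map
$V\to\A^{n-1}_B$.
\end{lemma}

\begin{proof}
The image of each fiber $V_b$ lies in the zero set of a non-zero polynomial
over $k(b)$. Spreading out from generic points, noetherian induction on $B$
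bounds the degrees of these polynomials. If $\nu$ exceeds the bound, then
in the new coordinates each of them is monic in $w_n$ up to a scalar, so
its zero set is finite over $\A^{n-1}_{k(b)}$.
\end{proof}

Let $\Omega$ be connected and \'etale over $\A^n_B$. The preimages
$\Omega_j$, $j\geq1$, of the components of $\partial B$ are smooth, and
$\Ztr(\partial\Omega)$ is the sum of its subsheaves $\Ztr(\Omega_j)$. So a
section over $\Omega$ of a sheaf with transfers $G$ which vanishes on all
$\Omega_j$ defines a map $M(\Omega,\partial\Omega)\to G$. For example, let
$g:\Omega\to\Delta$ send each $\Omega_j$ into a face, and let $c$ be a
section of $\Theta$ over $\Omega$. The product of $g$ and $c$, restricted
to the diagonal, is then a map
$$g\cdot c:M(\Omega,\partial\Omega)\to\Theta(\Delta,\partial\Delta).$$

\begin{proposition}\label{gysin}
Let $\Omega$ and $g$ be as above, and let $V\subseteq\Omega$ be an integral
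closed subscheme of codimension $m$. Suppose that $V\to B$ is generically
smooth, and that all its fibers have dimension at most $e=n-m$. Then there
are a map
$$\gamma:M(\Omega,\partial\Omega)\to\Theta(V,\partial V)$$
and a section $c$ of $\Theta$ over $\Omega$ such that
\begin{enumerate}
\item $(g|_V)_*\circ\gamma=g\cdot c$ in $\D$;
\item the class of $c$ in $CH^m(\Omega)$ is $\pm[V]$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) We change coordinates on $\A^n=\A^e\times\A^m$ so that $V\to\A^e_B$ is
quasi-finite and generically \'etale. First order them so that
$dw_1,\ldots,dw_e$ is a basis of the differentials of $V/B$ at the generic
point, and then apply Lemma \ref{nagata} $m$ times. In characteristic zero
the resulting map is automatically generically \'etale. In characteristic
$p$ we take $\nu$ divisible by $p$, so that the $dw_i$ do not change.

Since $\Omega\to\A^n_B$ is \'etale, the graph $\Gamma\cong V$ of the
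inclusion is open in $\Omega\times_{\A^n_B}V$. Let $R$ be its complement,
and put
$$W=(\Omega\times_{\A^e_B}V)-R.$$
Let $v:W\to V$ be the second projection, and let $f:W\to\A^m$ be the
difference of the $\A^m$-coordinates of the two factors. The map
$(v,f):W\to V\times\A^m$ is \'etale, so $W$ is reduced of pure dimension
$\dim\Omega$. Moreover $W\to\Omega$ is quasi-finite, and $f^{-1}(0)=\Gamma$
is finite over $\Omega$.

b) These data define a section of $\Theta(V)$, in the manner of Voevodsky's
framed correspondences. Let $U\to\Omega$ be \'etale, and let
$W'\subseteq W_U$ be open and closed, finite over $U$, with
$\Gamma_U\subseteq W'$. Such $W'$ exist Nisnevich locally: over a henselian
local scheme, take those local components of the finite part of $W_U$ whose
closed point lies in $\Gamma_U$. The cycle $(v,f)_*[W']$ is a finite
correspondence from $U$ to $V\times\A^m$. Two choices of $W'$ differ by
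components on which $f$ has no zero, so they give the same section of
$\Theta(V)$. Hence these sections glue to a section $\gamma$ over $\Omega$.
The henselian description shows that $\gamma$ does not change if $W$ is
replaced by an open neighborhood of $\Gamma$.

The two projections of $W$ agree over $B$. Therefore the restriction of
$(v,f)_*[W']$ to $U\times_\Omega\Omega_j$ is supported in
$\partial V\times\A^m$, and $\gamma$ induces a map as in the statement. Let
$c$ be the image of the section $\gamma$ under $\Theta(V)\to\Theta$.

c) Let $g_0,g_1:W\to\Delta$ be the compositions of $g$ with the two
projections. Over $\Omega_j$ both take values in the same face, and so does
$(1-\lambda)g_0+\lambda g_1:W\times\A^1\to\Delta$. Using this map in place
of $v$ in b), we get a section of $\Theta(\Delta,\partial\Delta)$ over
$\Omega\times\A^1$ which vanishes on all $\Omega_j\times\A^1$. It restricts
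to $g\cdot c$ at $\lambda=0$ and to $(g|_V)_*\gamma$ at $\lambda=1$. This
proves (1).

d) The section $c$ vanishes on $\Omega-V$, where we can take
$W'=\emptyset$. So it defines an element of
$\Hom_\D(M(\Omega,\Omega-V),\Theta)=\Z\cdot[V]$, and we show that this is a
generator. For this we can shrink $\Omega$ around the generic point of $V$,
and so assume that $V\to\A^e_B$ is \'etale. Then $W\to\Omega$ is \'etale
and $f$ is smooth. After shrinking $W$ around $\Gamma$, the preimage of $V$
in $W$ is $\Gamma$. For $U=W$ we can now take $W'$ to be the diagonal,
which shows that $c|_W$ is the pull-back along $f$ of the tautological
section of $\Theta$ over $\A^m$. That section generates
$\Hom_\D(M(\A^m,\A^m-0),\Theta)$, so $c|_W=\pm[f^{-1}(0)]=\pm[\Gamma]$.
This proves (2).
\end{proof}

\subsection{Lifting the fundamental class}
We now prove Theorem \ref{lift}. Choose $B$ as in Lemma \ref{flat}.

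We first replace $\PP^m$ by a scheme which is \'etale over an affine space.
Let $J\to\PP^m$ be Jouanolou's affine bundle, with $J$ the complement of
the incidence divisor in the product of $\PP^m$ and its dual. Embed the
smooth affine variety $J$ in some $\A^s$, and choose a complement
$\mathcal N$ to the tangent bundle of $J$ in $J\times\A^s$. The addition
map $\mathcal N\to\A^s$ is \'etale on an open neighborhood $O$ of the zero
section $J$. The composition $O\to J\to\PP^m$ is smooth of relative
dimension $s-m$. Put
$$\Omega=\Omega_0\times O,\qquad V=V_0\times_{\PP^m}O,\qquad n=q+1+s,$$
and let $g:\Omega\to\Omega_0\to\Delta$ be induced by $\rho$. Then $\Omega$
is connected and \'etale over $\A^n_B$, and $V$ is integral and closed of
codimension $m$ in $\Omega$. The fibers of $V\to B$ have dimension at most
$n-m$ by Lemma \ref{flat}, and $V\to B$ is generically smooth because $V_0$
is birational to $\Omega_0$. So Proposition \ref{gysin} provides $\gamma$
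and $c$.

Let $\epsilon:E\times J\to\Omega$ be the inclusion, and view the map of
Lemma \ref{tau} as $\tau:\Theta\to M(J)$. Since $\Ztr(\partial E)$ is
resolved by the smooth intersections of the components of $\partial E$, we
have $M(E,\partial E)\otimes M(S)\cong M(E\times S,\partial E\times S)$ for
smooth $S$. Define $\zeta$ as the composition
$$\Z[q]\otimes\Theta\xrightarrow{\xi\otimes\tau}
M(E,\partial E)\otimes M(J)\xrightarrow{\ \epsilon\ }
M(\Omega,\partial\Omega)\xrightarrow{\ \gamma\ }\Theta(V,\partial V)
\longrightarrow\Theta(Y,\partial Y).$$

To compute $\pi_*\zeta$, consider
$$c'=c\circ\epsilon\circ(\id\otimes\tau):M(E)\otimes\Theta\to\Theta.$$
By Proposition \ref{cancel}, $\Hom_\D(M(E)\otimes\Theta,\Theta)=H^0(E,\Z)
=\Z$. So $c'$ is $d$ times the map induced by $E\to\Spec k$, and the
integer $d$ can be read off at any rational point of $E$, for instance at
$x=(1,\ldots,1)$, $u=(1,0,\ldots,0)$. The class of $c$ is the pull-back of
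$\pm[V_0]\in CH^m(\Omega_0\times\PP^m)$. As $V_0\to\Omega_0$ is birational,
$[V_0]$ has degree one on the fibers $\PP^m$. Hence $d=\pm1$ by Lemma
\ref{tau}.

The composition $V\to Y\to\Delta$ is $g|_V$. Let
$\delta:M(E,\partial E)\to M(E,\partial E)\otimes M(E)$ be the diagonal. By
Proposition \ref{gysin}(1) and Lemma \ref{xi},
\begin{align*}
\pi_*\zeta&=(g\cdot c)\circ\epsilon\circ(\xi\otimes\tau)
=\mu\circ(\rho\otimes c')\circ(\delta\xi\otimes\id_\Theta)\\
&=d\,\mu\circ(\rho_*\xi\otimes\id_\Theta)=d\,\sigma(\iota).
\end{align*}
By Proposition \ref{cancel} for the pair $(Y,\partial Y)$, we can write
$\zeta=\sigma(y)$ with $y\in H_q^S(Y,\partial Y)$. Since $\sigma$ is
natural and injective, $\pi_*y=\pm\iota$.\qed

\subsection{The general case}
We deduce Theorem \ref{acyclic}. The homology presheaves of $C_*(P)$ are
homotopy invariant with transfers. By (V2) it is enough to show that
$C_*(P)(K)$ is acyclic for every function field $K=k(U)$. Applying
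\eqref{rep} to the kernel and cokernel of $P\to P_\Nis$, we can assume that
$P$ is a Nisnevich sheaf.

After shrinking $U$, a homology class of degree $q$ is represented by some
$a\in P(U\times\Delta^q)$ which vanishes on all faces. Choose
$Y\to U\times\Delta^q$ as in the hypothesis. Finite correspondences over
$K$ spread out over open subsets of $U$, so composition with $a$ is a map
of complexes
$${\rm Cor}_K(\Delta^*_K,\Delta^q_K)\to C_*(P)(K).$$
It sends the identity of $\Delta^q_K$ to $a$. It kills the chains in
$\partial\Delta^q_K$, which are sums of chains in faces, and it kills the
chains coming from $Y_K$. By Theorem \ref{lift} over the field $K$, the
identity is a sum of chains of these two kinds and a boundary. Hence $a$ is
a boundary.

For the last assertion, suppose that $P_{cdh}=0$ and $a\in P(U)$. By
\cite[12.28]{mvw}, $a$ vanishes on a Nisnevich cover $Y'$ of a proper
cdh-cover $Y$ of $U$. Replace $Y$ by an integral closed subscheme
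birational to $U$, and $Y'$ by its preimage. Since $\Ztr(Y')\to\Ztr(Y)$ is
a surjection of Nisnevich sheaves, $\Ztr(Y)\to P_\Nis$ is zero.\qed

\section{Applications}
\subsection{Motivic theories}
For $r\geq0$ and smooth $U$, the group $z_{equi}(X,r)(U)$ is free on the
integral closed subschemes of $U\times X$ which are equidimensional of
relative dimension $r$ over $U$. We use the following facts from
\cite[\S3]{sv}. The presheaves $z_{equi}(X,r)$ and $c_{equi}(X,0)$ extend
to presheaves with transfers on all schemes, compatibly with proper
push-forward and flat pull-back (finite flat pull-back for $c_{equi}$). A
section over an integral scheme $Y$ is determined by its generic fiber. A
closed subscheme of $Y\times X$ which is flat over $Y$, and of relative
dimension $r$ (respectively finite), defines a section.

\begin{proposition}\label{cycles}
Let $P$ be $z_{equi}(-,r)$ or $c_{equi}(-,0)$. For an abstract blow-up
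$X'\to X$ with center $Z$ and preimage $Z'$, the sequence
$$0\to P(Z')\to P(X')\oplus P(Z)\to P(X)$$
of presheaves on $\Sm/k$ is exact. For $Z\subseteq X$ closed, so is
$$0\to z_{equi}(Z,r)\to z_{equi}(X,r)\to z_{equi}(X-Z,r).$$
In both cases, $C_*(Q)_\Zar$ is acyclic for the cokernel $Q$ of the last
map.
\end{proposition}

\begin{proof}
Exactness is seen on the generic points of cycles. We verify the hypothesis
of Theorem \ref{acyclic} by flattening, as in \cite[Thm.~5.11]{fv}. Any two
modifications of $U$ are dominated by a third, so it suffices to consider
the class in $Q(U)$ of an integral cycle $S$.

In the first case we can assume $S\not\subseteq U\times Z$, and let $S'$ be
the strict transform of $S$ in $U\times X'$. In the second case let $S'$ be
the closure of $S$ in $U\times X$. By \cite{rg} there is a blow-up $Y\to U$
over which the strict transform $S''$ of $S'$ is flat. If $S$ is finite
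over $U$ in the first case, then $S''$ is proper, hence finite, over $Y$.
So $S''$ defines a section over $Y$ of the middle term. Its image agrees
with the pull-back of $S$ generically, hence everywhere. Therefore
$\Ztr(Y)\to\Ztr(U)\to Q$ is zero.
\end{proof}

We use the same definitions of the homology theories as
\cite[\S4.2]{geisser}. For $r\geq0$ they read
\begin{align*}
H_i^{BM}(X,A(r))&=H_{i-2r}\big(C_*(z_{equi}(X,r))(k)\otimes A\big),\\
H_i(X,A(r))&=H^{2r-i}_{\{0\}}\big(\A^r,C_*(\Ztr(X))\otimes A\big).
\end{align*}
For $r<0$ one puts
$H_i^{BM}(X,A(r))=H^{BM}_{i-2r}(X\times\A^{-r},A(0))$, and $H_i(X,A(r))$ is
the cokernel of the split injection
$$H_{i-2r-1}(X,A(0))\to H_{i-2r-1}(X\times(\A^{-r}-0),A(0))$$
given by the point $1$.

\begin{proof}[Proof of Theorem \ref{main}]
We can assume $A\neq0$. Let $\Lambda\subseteq\Q$ be the ring obtained from
$\Z$ by inverting the primes which act invertibly on $A$. Let $P$ be one of
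the functors $z_{equi}(-\times W,r)$ or $c_{equi}(-\times W,0)$, for a fixed
scheme $W$, and let $C$ be the cone of
$$C_*(P(X_\bullet))\to C_*(P(X)).$$

Fix a function field $K$. By Proposition \ref{cycles}, the functor
$C_*(P(-))(K)$ has the blow-up property. Pull-back of cycles along a finite
flat map $p$ commutes with proper push-forward, and $p_*p^*$ is
multiplication by the degree. If a prime $l$ is not invertible in
$\Lambda$, then a zero-cycle whose degree is invertible on $A$ involves a
point of degree prime to $l$. So $X_\bullet$ is an $l$-hyperenvelope, and
$C(K)\otimes\Z_{(l)}$ is acyclic by Theorem \ref{general}. Taking for $N$
all positive integers, we see that $C(K)\otimes\Q$ is acyclic as well.
Hence $C(K)\otimes\Lambda$ is acyclic.

The homology presheaves of $C\otimes\Lambda$ are homotopy invariant with
transfers, so $(C\otimes\Lambda)_\Zar$ is acyclic by (V2). Its stalks are
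complexes of flat $\Lambda$-modules, and thus $(C\otimes A)_\Zar$ is
acyclic. Now take sections over $k$, or cohomology of $\A^r$ with support
in the origin, and filter by simplicial degree. The resulting spectral
sequences converge because these functors have finite cohomological
dimension. Negative weights are covered by $W=\A^{-r}$ and $W=\A^{-r}-0$.
\end{proof}

\subsection{Other applications}
\begin{proof}[Proof of Corollary \ref{cor}]
Parts (1) and (2) follow from Proposition \ref{cycles}, since the
presheaves of cycles are torsion free. In (3) we can assume $A=\Z$, and, by
homotopy invariance of higher Chow groups, that $r\geq0$. We have to show
that the inclusion of $C_*(z_{equi}(X,r))(k)$ into Bloch's complex
$z_r(X,*)$ is a quasi-isomorphism. For affine equidimensional $X$ over any
field this is \cite[Thm.~2.1]{suslin}. Both sides satisfy localization, by
(2) and by \cite{bloch}, \cite{levine}. Removing an irreducible affine open
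subset of $X$, we conclude by noetherian induction.
\end{proof}

Finally, we show that $A$-envelopes are the right class of covers.

\begin{proposition}\label{sharp}
Let $\Lambda$ be a subring of $\Q$, and $Y\to X$ a proper map. The
following are equivalent:
\begin{enumerate}
\item $Y\to X$ is a $\Lambda$-envelope;
\item for every closed subscheme $Z\subseteq X$ and every $r\geq0$, the
\v Cech nerve of $Y\times_XZ\to Z$ satisfies descent for
$H^{BM}_*(-,\Lambda(r))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Theorem \ref{main} shows that (1) implies (2). Conversely, let $Z$ be the
closure of a point $x\in X$, and $r=\dim Z$. In the lowest degree, descent
implies that
$$H^{BM}_{2r}(Y\times_XZ,\Lambda(r))\to
H^{BM}_{2r}(Z,\Lambda(r))=\Lambda\cdot[Z]$$
is surjective. The image is generated by the degrees of the closed points
of the fiber $Y_x$, so their greatest common divisor is a unit in
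$\Lambda$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{sga4} M.~Artin, A.~Grothendieck, J.-L.~Verdier, Th\'eorie des
topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 2, Lecture Notes
in Math. 270.

\bibitem{bloch} S.~Bloch, The moving lemma for higher Chow groups,
J. Algebraic Geom. 3 (1994), 537--568.

\bibitem{chk} J.-L.~Colliot-Th\'el\`ene, R.~Hoobler, B.~Kahn, The
Bloch-Ogus-Gabber theorem, Fields Inst. Commun. 16 (1997), 31--94.

\bibitem{druzhinin} A.~Druzhinin, Strict homotopy invariance via
compactified homotopies and correspondences, and fibres of essentially
smooth schemes over one-dimensional base schemes, arXiv:2108.01006.

\bibitem{ehik} E.~Elmanto, M.~Hoyois, R.~Iwasa, S.~Kelly, Cdh descent,
cdarc descent, and Milnor excision, Math. Ann. 379 (2021);
arXiv:2002.11647.

\bibitem{fv} E.~Friedlander, V.~Voevodsky, Bivariant cycle cohomology, in:
Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. 143
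(2000), 138--187.

\bibitem{fulton} W.~Fulton, Introduction to toric varieties, Ann. of Math.
Stud. 131 (1993).

\bibitem{geisser} T.~Geisser, Homological descent for motivic homology
theories, Homology Homotopy Appl. 16 (2014); arXiv:1401.7775.

\bibitem{gs} T.~Geisser, A.~Schmidt, Tame class field theory for singular
varieties over algebraically closed fields, Doc. Math. 21 (2016);
arXiv:1309.4068.

\bibitem{gillet} H.~Gillet, Homological descent for the $K$-theory of
coherent sheaves, Lecture Notes in Math. 1046 (1984), 80--103.

\bibitem{hp} P.~Haine, P.~Pstr\c{a}gowski, Spectral weight filtrations,
arXiv:2309.15072.

\bibitem{kelly} S.~Kelly, Triangulated categories of motives in positive
characteristic, thesis, arXiv:1305.5349.

\bibitem{levine} M.~Levine, Techniques of localization in the theory of
algebraic cycles, J. Algebraic Geom. 10 (2001), 299--363.

\bibitem{mvw} C.~Mazza, V.~Voevodsky, C.~Weibel, Lecture notes on motivic
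cohomology, Clay Math. Monographs 2 (2006).

\bibitem{rg} M.~Raynaud, L.~Gruson, Crit\`eres de platitude et de
projectivit\'e, Invent. Math. 13 (1971), 1--89.

\bibitem{suslin} A.~Suslin, Higher Chow groups and \'etale cohomology, Ann.
of Math. Stud. 143 (2000), 239--254.

\bibitem{suslinnp} A.~Suslin, Motivic complexes over nonperfect fields,
Ann. K-Theory 2 (2017), 277--302.

\bibitem{sv} A.~Suslin, V.~Voevodsky, Relative cycles and Chow sheaves,
Ann. of Math. Stud. 143 (2000), 10--86.

\bibitem{tevelev} J.~Tevelev, Compactifications of subvarieties of tori,
Amer. J. Math. 129 (2007), 1087--1104.

\bibitem{tian} C.~Tian, Resolution of singularities in positive
characteristic: Frobenius-Hasse towers and exceptional-history descent,
arXiv:2608.20066.

\bibitem{vpre} V.~Voevodsky, Cohomological theory of presheaves with
transfers, Ann. of Math. Stud. 143 (2000), 87--137.

\bibitem{vchow} V.~Voevodsky, Motivic cohomology groups are isomorphic to
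higher Chow groups in any characteristic, Int. Math. Res. Not. 2002, no.~7,
351--355.

\bibitem{vcancel} V.~Voevodsky, Cancellation theorem, Doc. Math., Extra
Vol. Suslin (2010), 671--685; arXiv:math/0202012.
\end{thebibliography}

\end{document}
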